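\documentclass[12pt]{article}
\usepackage[a4paper,margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\uL}{\underline\Lambda}

\title{The exact Hausdorff constants of the boundary of the Brownian disk and of the Brownian sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
On the boundary of the Brownian disk, the Hausdorff measure with gauge $s^2\log\log(1/s)$ is known to be a deterministic multiple of the uniform measure. We prove that the factor is $6\pi^2$, and likewise for the Brownian half-plane. We also prove that, on the Brownian sphere, the Hausdorff measure with gauge $s^4\log\log(1/s)$ is $3\Gamma(1/4)^8/(32\pi^2)$ times the volume measure. Both values follow from an asymptotic isodiametric inequality: at the scale of the iterated logarithm, sets of diameter $2r$ carry no more mass than balls of radius $r$.
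\end{abstract}

\section*{Introduction}

The Brownian disk $\mathbb D$ is the random compact metric space that describes large random planar maps with a boundary \cite{Bet,BM}. We consider the free disk of perimeter $1$. Its boundary $\partial\mathbb D$ is equipped with the restriction of the metric of $\mathbb D$ and with the uniform probability measure $\lambda$. For small $s>0$, set
\[
h_\alpha(s)=s^\alpha\log\log(1/s),
\]
and let $m^{h_\alpha}$ be the Hausdorff measure obtained from the sums $\sum_i h_\alpha(\diam U_i)$.

Metz-Donnadieu \cite{MD} proved that $\lambda=\kappa\, m^{h_2}$ on $\partial\mathbb D$ for a deterministic $\kappa\in(0,\infty)$. His work follows that of Le Gall \cite{LGvol}, who showed that the volume measure of the Brownian sphere is proportional to $m^{h_4}$. In both papers the constant comes from a zero--one law, which does not give its value, and Le Gall writes that computing it exactly ``seems hopeless''. We know of no later determination of either constant. Here we compute both.

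\begin{theorem}\label{thm:disk}
Almost surely, $m^{h_2}=6\pi^2\lambda$ on $\partial\mathbb D$. In other words, $\kappa=1/(6\pi^2)$.
\end{theorem}

By \cite{MD}, the Brownian half-plane $\mathbb H$ has the same constant as the disk.

\begin{corollary}\label{cor:half}
Almost surely, $m^{h_2}$ is $6\pi^2$ times the uniform measure on $\partial\mathbb H$.
\end{corollary}

Let $(\mathbb S,D,\Vol)$ be the Brownian sphere of volume $1$, normalized as in \cite{LGvol}.

\begin{theorem}\label{thm:sphere}
Almost surely, on $\mathbb S$,
\[
m^{h_4}=\frac{3\,\Gamma(1/4)^8}{32\pi^2}\,\Vol\approx 283.6\,\Vol .
\]
\end{theorem}

We take the proportionality theorems of \cite{MD,LGvol} as given, and identify the constants through densities. In a metric space with a measure $\mu$, let $B_r(x)$ be the closed ball and set
\[
M(x,r)=\sup\{\mu(U):\ U\text{ closed},\ x\in U,\ \diam U\le 2r\}.
\]
Define
\[
\theta_2=\frac{3\pi^2}{2},\qquad \theta_4=\frac{3\,\Gamma(1/4)^8}{512\pi^2}.
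\]

\begin{theorem}\label{thm:density}
Let $(E,\mu,\alpha)$ be $(\partial\mathbb D,\lambda,2)$ or $(\mathbb S,\Vol,4)$. Almost surely, for $\mu$-almost every $x\in E$,
\begin{equation}\label{eq:density}
\limsup_{r\downarrow0}\frac{M(x,r)}{h_\alpha(r)}=\limsup_{r\downarrow0}\frac{\mu(B_r(x))}{h_\alpha(r)}=\frac1{\theta_\alpha}.
\end{equation}
\end{theorem}

The first equality is the main point. The inclusions available for free only give $\mu(B_r(x))\le M(x,r)\le\mu(B_{2r}(x))$, so even sharp estimates on balls leave a factor $2^\alpha$ undetermined. This difficulty does not arise on the level sets of the Brownian tree, which are ultrametric, and for which Duhalde \cite{Duh} found the exact constant.

On the boundary, the value for balls comes from the theorem of Ciesielski and Taylor \cite{CT}. We treat general sets by cutting the half-plane into geodesic slices, as in \cite{BM}, and observing that a short path crosses few of them. On the sphere, the value for balls comes from the blow-up of a differential equation. We treat general sets with a covering theorem for planar graphs \cite{CEV,Bou}, together with a surgery on Miermont's bijection \cite{Mie} which compares a union of balls with a single ball.

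Section 1 collects the results that we use. Section 2 deals with the boundary, Sections 3 and 4 with the sphere, and Section 5 proves the theorems. The letter $C$ denotes constants that may change from line to line.

\section{Preliminaries}

\subsection{The Brownian snake}

Let $\N_x$ be the excursion measure of the Brownian snake started at $x$, normalized so that the lifetime exceeds $\eps$ with mass $1/(2\eps)$. A snake trajectory $\omega$ has a duration $\sigma$, a head function $\hat\omega$ and a minimum $W_*=\min\hat\omega$. It codes a real tree labelled by $\hat\omega$. For $y<x$,
\begin{equation}\label{eq:min}
\N_x(W_*\le y)=\frac{3}{2(x-y)^2}.
\end{equation}

\subsection{The Brownian half-plane and the Brownian disk}

We use the construction of \cite{CC,LGbdry}, as presented in \cite{MD}. Let $(Z_t)_{t\ge0}$ and $(Z_{-t})_{t\ge0}$ be independent copies of $\sqrt3$ times a five-dimensional Bessel process started at $0$. Give $t\in\R$ the label $Z_t$. Given $Z$, graft labelled trees on $\R$ according to a Poisson measure of intensity $2\dd t\,\N_{Z_t}(\mathrm d\omega;\,W_*>0)$.

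Let $(\gamma(u))_{u\in\R}$ be the contour exploration of this forest, with $\gamma(0)=0$, and let $\Lambda_u$ be the label of $\gamma(u)$. For $u\le v$ set
\[
\uL(u,v)=\max\Big(\min_{[u,v]}\Lambda,\ \inf_{\R\setminus(u,v)}\Lambda\Big),\qquad
D^\circ(u,v)=\Lambda_u+\Lambda_v-2\uL(u,v),
\]
and extend these functions symmetrically. A \emph{chain} is a finite sequence of contour times. A step from $u$ to $v$ is \emph{free} if $\gamma(u)=\gamma(v)$. Otherwise it costs $D^\circ(u,v)$. The infimum of the total costs of chains defines a pseudo-metric $D$, and $\mathbb H$ is the quotient space.

The boundary $\partial\mathbb H$ is identified with $\R$, its uniform measure $\lambda$ is Lebesgue measure, and $D(0,t)=Z_t$. Multiplying distances by $r$ and $\lambda$ by $r^2$ preserves the law of $\partial\mathbb H$. The disk is built in the same way from a Bessel bridge on $[0,1]$. We use the following facts.

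\begin{itemize}
\item[(D1)] There is a deterministic $c\in(0,\infty)$ such that $m^{h_2}=c\lambda$ a.s., both on $\partial\mathbb D$ and on $\partial\mathbb H$ \cite[Theorem 0.1, Corollary 0.2]{MD}.
\item[(D2)] The law of $\mathbb D$ is invariant under moving the root by a fixed length along the boundary \cite[Lemma 1.4]{MD}.
\item[(D3)] The law of the germ of $(\partial\mathbb D,D,\lambda)$ at the root is absolutely continuous with respect to that of $(\partial\mathbb H,D,\lambda)$ \cite[proof of Proposition 1.7]{MD}.
\item[(D4)] Let $O_r=\lambda\{t\ge0:Z_t\le r\}$. By \cite{CT}, $3O_r/r^2$ is distributed as the hitting time of $1$ by a three-dimensional Bessel process started at $0$. Hence $\E[e^{\theta O_r}]<\infty$ for $\theta<\theta_2/r^2$. Also by \cite{CT}, $\limsup_{r\downarrow0}O_r/h_2(r)=1/\theta_2$ a.s.
\end{itemize}

\subsection{The Brownian sphere}

The sphere $\mathbb S$ is the analogous quotient of $[0,1]$ under $\P=\N_0(\cdot\mid\sigma=1)$. Write $\mathbf p:[0,1]\to\mathbb S$ for the projection, so that $\Vol$ is the image of Lebesgue measure. If $x_*$ is the point of minimal label, then $D(x_*,\mathbf p(s))=\hat\omega(s)-W_*$. Under $\P$ or $\N_0$, set
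\[
V_r=\Vol(B_r(x_*))=\int_0^\sigma\one_{\{\hat\omega(s)-W_*\le r\}}\dd s .
\]
Facts (S1)--(S4) are in \cite[Theorem 1 and Sections 2--3]{LGvol}, and (S5) is \cite[Theorem 7]{LGdisks}.

\begin{itemize}
\item[(S1)] There is a deterministic $c\in(0,\infty)$ such that $m^{h_4}=c\,\Vol$ a.s.
\item[(S2)] The measure $\P$ is invariant under re-rooting the snake at a fixed time $t$. The sphere has the same law whether it is pointed at $x_*$, at $\mathbf p(t)$, or at a point sampled from $\Vol$.
\item[(S3)] There is $C_0$ such that $\E[V_r^p]\le C_0^p\,p!\,r^{4p}$ for all $r>0$ and all integers $p\ge1$.
\item[(S4)] Let $X$ be a nine-dimensional Bessel process started at $0$, with last passage times $\mathcal L_a$. Given $X$, let $\sum_i\delta_{(t_i,\omega_i)}$ be Poisson with intensity $4\dd t\,\N_{X_t}(\mathrm d\omega;\,W_*>0)$. Put $\mathcal V_r(\omega)=\int_0^\sigma\one_{\{\hat\omega(s)\le r\}}\dd s$. Under $\N_0(\cdot\mid W_*=-a)$, the process $(V_r)_{r>0}$ is distributed as $\big(\sum_{t_i\le \mathcal L_a}\mathcal V_r(\omega_i)\big)_{r>0}$.
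\item[(S5)] Let $Q_n$ be a uniform rooted quadrangulation with $n$ faces, and let $a_n=(8n/9)^{1/4}$. With its graph distance divided by $a_n$ and its uniform probability on vertices, $Q_n$ converges in law to $\mathbb S$ in the Gromov--Hausdorff--Prohorov sense.
\end{itemize}

\subsection{Hausdorff measures}

By compactness, $M(x,r)$ is an upper semicontinuous function of the pointed measured space, so it is a random variable. The next lemma is a form of the classical density theorem \cite[2.10.17--19]{Fed}.

\begin{lemma}\label{lem:density}
Let $\mu$ be a probability measure on a compact metric space, with $m^{h_\alpha}=c\mu$ for some $c\in(0,\infty)$. If \eqref{eq:density} holds $\mu$-almost everywhere, then $c=2^\alpha\theta_\alpha$.
\end{lemma}

\begin{proof}
Write $h=h_\alpha$ and $b=2^\alpha\theta_\alpha$, and fix $\eta\in(0,1)$. Note that $h(2r)/h(r)\to2^\alpha$.

Let $A_n$ be the set of $x$ such that $M(x,r)\le(1+\eta)h(2r)/b$ for all $r\le1/n$. A closed set $U$ of diameter at most $2/n$ that meets $A_n$ satisfies $\mu(U)\le(1+\eta)h(\diam U)/b$. So the outer $\mu$-measure of $A_n$ is at most $(1+\eta)c/b$. Letting $n\to\infty$ gives $c\ge b/(1+\eta)$.

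Conversely, for any $\delta>0$, the balls $B_r(x)$ with $r\le\delta$ and $\mu(B_r(x))\ge(1-\eta)h(2r)/b$ form a fine cover of a fixed set $A$ of full measure. Vitali's lemma \cite[2.8.6]{Fed} provides disjoint such balls $B_{r_i}(x_i)$ with
\[
A\subset\bigcup_{i\le n}B_{r_i}(x_i)\cup\bigcup_{i>n}B_{5r_i}(x_i)\qquad\text{for every }n.
\]
We have $\sum_ih(2r_i)\le b/(1-\eta)$ and $h(10r_i)\le5^\alpha h(2r_i)$. Letting $n\to\infty$ and then $\delta\to0$ gives $c=m^h(A)\le b/(1-\eta)$.
\end{proof}

\section{Sets of small diameter on the boundary}

In this section we work in $\partial\mathbb H$ and prove the following estimate.

\begin{proposition}\label{prop:bdry}
For every $\theta\in(0,\theta_2)$, we have $\E[e^{\theta M(0,1)}]<\infty$.
\end{proposition}

Fix $\eps\in(0,1)$. Let $I\subset(0,\infty)$ be a compact interval whose endpoints carry no tree. This holds a.s.\ for the intervals used below, since their endpoints depend only on $Z$. The times at which $\gamma$ visits $I$ or a tree grafted on $I$ form an interval $[a,b]$, called the \emph{block} of $I$. Define $\ell(I)=\min_{[a,b]}\Lambda$ and
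\begin{align*}
\partial_-I&=\{u\in[a,b]:\ \Lambda_u=\min\nolimits_{[a,u]}\Lambda\ge\ell(I)+\eps\},\\
\partial_+I&=\{u\in[a,b]:\ \Lambda_u=\min\nolimits_{[u,b]}\Lambda\ge\ell(I)+\eps\}.
\end{align*}
These sets are the two geodesic sides of the slice coded by the block, stopped before they merge. The \emph{width} $w(I)$ is the infimum of the costs of chains in $[a,b]$ from $\partial_-I$ to $\partial_+I$, with $\inf\varnothing=\infty$. Finally, let
\[
Y(I)=\lambda\big\{t\in I:\ Z_t\le 2\wedge(\ell(I)+1+2\eps)\big\}.
\]

Since $\Lambda_0=0$, we have $\uL(u,v)=\min_{[u,v]}\Lambda$ inside a block. Thus $\ell(I)$, $w(I)$ and $Y(I)$ depend only on the forest over $I$. We define them by the same formulas under the law $\P_z$ of the forest over $\R_+$ with $Z_0=z$.

\begin{lemma}\label{lem:cross}
Let $0<s<t$, and let $I_1,\dots,I_n\subset(s,t)$ be disjoint intervals with $w(I_k)\ge\delta$ and $\ell(I_k)+\eps\le H$ for all $k$. Then
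\[
D(s,t)\ge\min(Z_s+Z_t-2H,\ n\delta).
\]
\end{lemma}

\begin{proof}
Consider a chain from $s$ to $t$. Each step costs at least the absolute change of label. So if a non-free step $(u,v)$ has $\uL(u,v)<H$, the total cost is at least
\[
(Z_s-\Lambda_u)+D^\circ(u,v)+(Z_t-\Lambda_v)\ge Z_s+Z_t-2H .
\]
Otherwise, every non-free step follows an arc of the circle $\R\cup\{\infty\}$ on which $\Lambda\ge H$. Such an arc avoids $0$ and contains none of the blocks $[a_k,b_k]$ entirely. Cut the circle at $0$ and order it with the positive times first.

Let $F_k$ equal $0$ before $[a_k,b_k]$ and $\delta$ after it. For $u\in[a_k,b_k]$, let $F_k(u)$ be the minimum of $\delta$ and the infimal cost of a chain in $[a_k,b_k]$ from $\partial_-I_k$ to $u$. Then $F_k=0$ on $\partial_-I_k$ and $F_k=\delta$ on $\partial_+I_k$. The function $F=\sum_kF_k$ increases by $n\delta$ between the two ends of the chain. It suffices to show that each step changes $F$ by at most its cost.

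This is clear if both ends of the step lie in the same block, or in the same component of the complement of the blocks. That covers all free steps. For any other step, with $u$ before $v$, the difference $F(v)-F(u)$ is the sum of at most two nonnegative terms: $\delta-F_k(u)$ if $u\in[a_k,b_k]$, and $F_j(v)$ if $v\in[a_j,b_j]$.

If $u\in[a_k,b_k]$, let $u'$ minimize $\Lambda$ on $[u,b_k]$. Then $\Lambda_{u'}\ge\uL(u,v)\ge H$, so $u'\in\partial_+I_k$ and
\[
\delta-F_k(u)\le D^\circ(u,u')=\Lambda_u-\Lambda_{u'}\le\Lambda_u-\uL(u,v).
\]
Similarly, minimizing $\Lambda$ on $[a_j,v]$ gives $F_j(v)\le\Lambda_v-\uL(u,v)$. The two bounds add up to $D^\circ(u,v)$.
\end{proof}

\begin{lemma}\label{lem:width}
For every $T>0$, we have $\sup_{z\in[0,2]}\P_z\big(w([1,1+T])<\delta\big)\to0$ as $\delta\downarrow0$.
\end{lemma}

\begin{proof}
The densities of $Z_1$ under $\P_z$, $z\le2$, are bounded by a single integrable function. By the Markov property and dominated convergence, it is enough to show that $w([0,T])>0$ holds $\P_y$-a.s.\ for every $y>0$.

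Consider the construction of the free pointed disk of perimeter $2T$ in \cite{Bet,BM}. It is the one described above, with $Z$ replaced by $\sqrt3$ times a Brownian bridge and with no constraint on the trees. Bettinelli \cite{Bet} proved that the following hold a.s.\ in that construction.
\begin{itemize}
\item[(a)] Two points of the forest are at $D$-distance $0$ only if they can be written $\gamma(u),\gamma(v)$ with $D^\circ(u,v)=0$.
\item[(b)] If $\Lambda$ has a one-sided local minimum at an interior time $u$, then $\gamma(u)$ is visited only at time $u$.
\end{itemize}
Take $I=[T/2,3T/2]$ in that disk, and suppose that the global minimum of $\Lambda$ is attained outside the block of $I$. Let $u\in\partial_-I$ and $v\in\partial_+I$. Then $D^\circ(u,v)\ge2\eps$. Each of $u,v$ is an endpoint of the block or a one-sided local minimum, so each is the only preimage of its image. Hence $D(u,v)>0$ by (a), and $w(I)>0$ by compactness.

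Given the forest over $I$, our supposition has positive probability. Therefore $w(I)>0$ a.s.

Up to a shift of labels, the forest over $[0,T]$ under $\P_y$ is absolutely continuous with respect to this forest over $I$. Indeed, this is true for $Z$, and given $Z$ the constraint $W_*>0$ removes a set of trees of finite intensity $3\int_0^TZ_t^{-2}\dd t$.
\end{proof}

\begin{lemma}\label{lem:block}
If $0<\vartheta<\theta_2(1+3\eps)^{-2}$, then $\sup_{y>0,\,T\ge1}\E_y[e^{\vartheta Y([0,T])}]<\infty$.
\end{lemma}

\begin{proof}
Write $\ell=\ell([0,T])$, and let $a\in[0,2]$ with $a<y$. By \eqref{eq:min},
\[
\P_y(\ell>a\mid Z)=\one_{\{\min_{[0,T]}Z>a\}}\exp\Big(-\int_0^T\Big(\frac3{(Z_t-a)^2}-\frac3{Z_t^2}\Big)\dd t\Big).
\]
With respect to Brownian motion of variance $3$ started at $y$, the law of $Z$ on $[0,T]$ has density
\[
\one_{\{\min Z>0\}}\,(Z_T/y)^2\exp\Big(-3\int_0^TZ_t^{-2}\dd t\Big).
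\]
So, for any functional $\Phi\ge0$ of the path on $[0,T]$,
\[
\E_y[\Phi(Z-a);\,\ell>a]=\E_{y-a}\Big[\Phi(Z)\Big(\frac{(y-a)(Z_T+a)}{yZ_T}\Big)^2\Big]\le\E_{y-a}\big[\Phi(Z)(1+2/Z_T)^2\big].
\]
Take $\Phi(Z)=\exp(\vartheta\lambda\{t\le T:Z_t\le1+3\eps\})$. By the Markov property at time $T-1$ and the comparison of Bessel processes, the right side is at most
\[
e^\vartheta\,\E_0\big[e^{\vartheta O_{1+3\eps}}\big]\,\E_0\big[(1+2/Z_1)^2\big],
\]
which is finite by (D4).

If $Y([0,T])>0$, then $0<\ell\le2$. So $a<\ell\le a+\eps$ for some $a\in\eps\mathbb Z\cap[0,2]$, and then $e^{\vartheta Y([0,T])}\le\Phi(Z-a)$. Summing over these finitely many values of $a$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:bdry}]
Choose $p>1$ and $\eps$ with $p\theta<\theta_2(1+3\eps)^{-2}$. For $T\ge1$ and $\delta>0$, set $\tau_0=0$ and, as long as $\tau_k<\infty$,
\begin{gather*}
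I_k=[\tau_k+1,\tau_k+1+T],\qquad \tau_{k+1}=\inf\{t\ge\tau_k+1+T:\ Z_t\le2\},\\
\xi_k=1+Y(I_k)+T\one_{\{w(I_k)<\delta\}}.
\end{gather*}
Since $Z$ is transient, only finitely many $\tau_k$ are finite. Let $S=\sum_{k:\tau_k<\infty}\xi_k$.

\emph{Step 1: $\E[e^{\theta S}]<\infty$ for suitable $T$ and $\delta$.}
For each $T$, Lemma \ref{lem:width} gives $\delta$ such that $e^{2p\theta T}\P_z(w(I_0)<\delta)\le1$ for all $z\le2$. With this choice, Lemma \ref{lem:block} gives
\[
\sup_{z\le2}\E_z[e^{p\theta\xi_0}]\le C,
\]
where $C$ does not depend on $T$. By transience and comparison, $\sup_{z\le2}\P_z(\tau_1<\infty)\to0$ as $T\to\infty$. By H\"older's inequality, we can therefore fix $T$ such that
\[
\sup_{z\le2}\E_z[e^{\theta\xi_0};\,\tau_1<\infty]\le\tfrac12 .
\]
The strong Markov property at the times $\tau_k$ now yields $\E[e^{\theta S}]\le C\sum_{n\ge0}2^{-n}$.

\emph{Step 2: comparison of $M(0,1)$ with $S$.}
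Let $U\subset\partial\mathbb H$ be closed, with $0\in U$ and $\diam U\le2$. Then $Z\le2$ on $U$, so the intervals $[\tau_k,\tau_k+1+T]$ cover $U\cap\R_+$.

Call $k$ \emph{exceptional} if $w(I_k)\ge\delta$ and there is $t_k\in U\cap I_k$ with $Z_{t_k}>\ell(I_k)+1+2\eps$. This forces $\ell(I_k)<1$. The measure of $U\cap[\tau_k,\tau_k+1+T]$ is at most $\xi_k$ if $k$ is not exceptional, and at most $\xi_k+T$ in any case.

Fix an integer $j\in[0,1/\eps]$. Let $k_1<\dots<k_n$ be the exceptional indices with $j\eps\le\ell(I_k)<(j+1)\eps$, and suppose that $n\ge3$. Apply Lemma \ref{lem:cross} with $s=t_{k_1}$, $t=t_{k_n}$, $H=(j+2)\eps$ and the intervals $I_{k_2},\dots,I_{k_{n-1}}$. Since $Z_s+Z_t-2H>2\ge D(s,t)$, we get $(n-2)\delta\le2$. Consequently
\[
\lambda(U\cap\R_+)\le S+T(1+1/\eps)(2+2/\delta).
\]

By symmetry, the same bound holds on $\R_-$ with a copy $S'$ of $S$ built from the forest over $\R_-$. The variables $S$ and $S'$ are independent and do not depend on $U$. Thus $M(0,1)\le S+S'+C$, and Step 1 concludes the proof.
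\end{proof}

\section{The volume of a ball in the Brownian sphere}

For $\theta,x>0$, set
\[
v(x)=\N_x\big[(e^{\theta\mathcal V_1}-1);\,W_*>0\big]\in[0,\infty].
\]
We locate the value of $\theta$ at which $v$ blows up. Related differential equations are used in \cite{CLG} to compute the volume of hulls.

\begin{lemma}\label{lem:ode}
If $\theta<\theta_4$, then $\E[\exp(4\int_0^\infty v(X_t)\dd t)]<\infty$. If $\theta>\theta_4$, then $v\equiv\infty$.
\end{lemma}

\begin{proof}
Let $G$ be the Green operator of Brownian motion on $(0,\infty)$ killed at rate $6/x^2$. Its kernel is $\frac27(x\wedge y)^4(x\vee y)^{-3}$. Write $v=\sum_{n\ge1}\theta^nv_n$, where $v_n(x)=\N_x[\mathcal V_1^n;\,W_*>0]/n!$.

By the moment formula of \cite[Theorem 2.2]{LGW} (see also \cite[Section 3]{LGvol}) and by \eqref{eq:min}, $v_n$ is $2^{n-1}$ times a sum over binary plane trees with $n$ leaves. In this sum each edge contributes the operator $G$ and each leaf the function $\one_{(0,1]}$. Splitting at the first node gives
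\[
v_1=G\one_{(0,1]},\qquad v_n=2G\Big(\sum_{j=1}^{n-1}v_jv_{n-j}\Big).
\]
Hence
\begin{equation}\label{eq:int}
v=G(\theta\one_{(0,1]}+2v^2).
\end{equation}
By induction on the partial sums of the series, $v\le\bar v$ for every $\bar v\ge0$ such that $\bar v\ge G(\theta\one_{(0,1]}+2\bar v^2)$.

Put $u_0(x)=3/(2x^2)$. The substitution $u=u_0-\bar v$ turns the equation $-\frac12\bar v''+6x^{-2}\bar v=\theta\one_{(0,1]}+2\bar v^2$ into
\begin{equation}\label{eq:ode}
u''=4u^2+2\theta\one_{(0,1]}.
\end{equation}
For $a\ge0$, consider the solution of \eqref{eq:ode} with $u(1)=a$ and $u'(1)=-\sqrt{8a^3/3}$. To the left of $1$ it satisfies $(u')^2=\frac83u^3+4\theta(u-a)$. So it blows up at distance
\[
\rho(a)=\int_0^\infty\frac{\dd y}{\sqrt{\frac83(y+a)^3+4\theta y}}
\]
from $1$, provided $\rho(a)\le1$. The function $\rho$ is continuous and decreases to $0$. The change of variables $y=\sqrt{3\theta/2}\,s$ gives
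\[
\rho(0)=\frac12\Big(\frac3{2\theta}\Big)^{1/4}\int_0^\infty\frac{\dd s}{\sqrt{s^3+s}}
=\Big(\frac3{2\theta}\Big)^{1/4}\frac{\Gamma(1/4)^2}{4\sqrt\pi}=\Big(\frac{\theta_4}\theta\Big)^{1/4}.
\]

\emph{The case $\theta>\theta_4$.}
Suppose that $v$ is finite at one point. By \eqref{eq:int} and the form of the kernel, it is finite everywhere, and $u=u_0-v$ is a $C^1$ solution of \eqref{eq:ode} on $(0,\infty)$.

We have $u'\le0$ on $[1,\infty)$, since otherwise $u$ would blow up at a finite point. As $u'$ is nondecreasing, $\int_1^\infty u^2<\infty$, so $u$ and $u'$ tend to $0$ at infinity. It follows that $a=u(1)\ge0$ and $u'(1)=-\sqrt{8a^3/3}$. But then $u$ blows up at $1-\rho(a)\ge1-\rho(0)>0$, a contradiction.

\emph{The case $\theta<\theta_4$.}
Choose $a>0$ with $\rho(a)=1$, and let $u$ be the corresponding solution. It is positive on $(0,\infty)$, it tends to $\infty$ at $0$, and $u(x)=\frac32(x+c)^{-2}$ on $[1,\infty)$ for some $c>-1$. Moreover,
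\[
(u^{-1/2})'=\sqrt{2/3}\,\Big(1+\tfrac32\theta(u-a)_+u^{-3}\Big)^{1/2}.
\]
Integrating from $0$ gives first $u\le u_0$, and then $u^{-1/2}=\sqrt{2/3}\,x(1+O(x^4))$ near $0$. Thus $\bar v=u_0-u$ is nonnegative and is $O(x^2)$ near $0$. It\^o's formula and Fatou's lemma give $\bar v\ge G(\theta\one_{(0,1]}+2\bar v^2)$, so $v\le\bar v$.

Let $f$ solve $\frac12f''+\frac4xf'+4\bar vf=0$ with $f(0)=1$ and $f'(0)=0$. It exists because $\bar v$ is bounded near $0$. The function $\phi=x^4f$ satisfies $\phi''=8u\phi$, so it is positive, increasing and convex. On $[1,\infty)$ it equals $A(x+c)^4+A'(x+c)^{-3}$, necessarily with $A>0$. Hence $\inf f>0$.

Finally, $f(X_t)\exp(4\int_0^t\bar v(X_s)\dd s)$ is a positive local martingale. The expectation in the statement is therefore at most $1/\inf f$.
\end{proof}

\begin{proposition}\label{prop:ball}
\begin{itemize}
\item[(i)] For every $\theta\in(0,\theta_4)$, there is $C$ such that $\P(V_r\ge Lr^4)\le Ce^{-\theta L}$ for all $r,L>0$.
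\item[(ii)] Almost surely, $\limsup_{r\downarrow0}V_r/h_4(r)\ge1/\theta_4$.
\end{itemize}
\end{proposition}

\begin{proof}
(i) Take $\theta<\theta'<\theta''<\theta_4$. By Lemma \ref{lem:ode} and the exponential formula for Poisson measures, $\sum_i\mathcal V_1(\omega_i)$ has a finite exponential moment of order $\theta''$. Then (S4), scaling and \eqref{eq:min} give
\[
\N_0(V_r\ge Lr^4,\ W_*<-\eta)\le C\eta^{-2}e^{-\theta''L}\qquad\text{for all }r,L,\eta>0.
\]
Apply this bound with $r$ replaced by $(\theta''/\theta')^{1/4}r$ and $L$ by $L\theta'/\theta''$. Restrict to $\{1\le\sigma\le\theta''/\theta'\}$ and rescale to duration $1$. We obtain
\[
\P(V_r\ge Lr^4,\ W_*<-\eta)\le C\eta^{-2}e^{-\theta'L}.
\]
We have $-W_*=D(x_*,\mathbf p(0))$. Re-rooting at a uniform time shows that the left side equals $\E[(1-V_\eta);\,V_r\ge Lr^4]$. Hence
\[
\P(V_r\ge Lr^4)\le2C\eta^{-2}e^{-\theta'L}+\P(V_\eta>1/2).
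\]
By (S3), the last term is at most $2\exp(-1/(4C_0\eta^4))$. Taking $\eta=1/L$ for $L\ge1$ proves (i).

(ii) As in \cite{LGvol}, we cut the spine at last passage times. Let
\[
\zeta_k=2^{4k}\sum_{i:\ \mathcal L_{2^{-k}}<t_i\le\mathcal L_{2^{-k+1}}}\mathcal V_{2^{-k}}(\omega_i).
\]
The pieces of $X$ between successive last passage times are independent. So the $\zeta_k$ are independent, and by scaling they have the same law.

For $\theta>\theta_4$, Lemma \ref{lem:ode} gives $\E[e^{\theta\zeta_0}]=\infty$, that is, $\sum_k\P(\theta\zeta_k>\log k)=\infty$. By the Borel--Cantelli lemma, $\limsup_k\zeta_k/\log k\ge1/\theta$ a.s. By (S4), this proves (ii) under $\N_0$, and then under $\P$ by scaling.
\end{proof}

\section{Sets of small diameter in the Brownian sphere}

Let $x_0,x_1,\dots$ be independent samples from $\Vol$, given $\mathbb S$. The goal of this section is the following analogue of Proposition \ref{prop:bdry}.

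\begin{proposition}\label{prop:sphere}
For every $\theta\in(0,\theta_4)$, there is $C$ such that $\P(M(x_0,r)>Lr^4)\le Ce^{-\theta L}$ for all $r\le1\le L$.
\end{proposition}

\subsection{Covering by a bounded number of balls}

\begin{lemma}\label{lem:cover}
There is an integer $N$ such that, almost surely, for every $r>0$, every subset of $\mathbb S$ of diameter at most $2r$ is covered by $N$ closed balls of radius $r$.
\end{lemma}

\begin{proof}
There is an absolute constant $N$ such that, in a finite planar graph, any family of pairwise intersecting balls is met by a set of at most $N$ vertices. This is a special case of the main theorem of \cite{Bou}, which extends \cite{CEV}.

By (S5) and Skorokhod's theorem, we may realize $\mathbb S$ as the Hausdorff limit of rescaled planar graphs inside a common compact space. A closed set $U$ of diameter at most $2r$ is then the limit of vertex sets $U_n$ of graph diameter at most $2R_n$, where the integers $R_n$ satisfy $R_n/a_n\to r$. The balls of radius $R_n$ centred on $U_n$ intersect pairwise. So $U_n$ is covered by $N$ balls of radius $R_n$. Subsequential limits of their centres give the required cover of $U$.
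\end{proof}

\subsection{Labelled maps}

A \emph{labelled map} is a rooted planar map with integer vertex labels that differ by at most $1$ along each edge and have minimum $1$. Let $\mathcal T_n$ be the set of labelled trees with $n$ edges. Then $|\mathcal T_n|=\frac{3^n}{n+1}\binom{2n}n$, so $|\mathcal T_{n+1}|/|\mathcal T_n|\to12$. For integers $k,R\ge1$, let $\mathcal M_{n,k}(R)$ be the set of labelled maps with $n$ edges and $k+1$ faces in which every cycle visits a label at most $R$.

We recall Miermont's bijection \cite[Section 2]{Mie}. Its input is a quadrangulation $q$ with $n$ faces and graph distance $\dist$, vertices $z_0,\dots,z_k$, and integer delays $d_0,\dots,d_k$ of minimum $0$. These must satisfy, for $i\ne j$,
\begin{equation}\label{eq:delays}
|d_i-d_j|<\dist(z_i,z_j),\qquad \dist(z_i,z_j)+d_i-d_j\in2\mathbb Z .
\end{equation}
Its output is a labelled map with $n$ edges and numbered faces $f_0,\dots,f_k$, which has the following properties.
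\begin{itemize}
\item Its vertices are those of $q$ other than the $z_i$, and it meets $q$ only at vertices.
\item The vertex $z_i$ lies in $f_i$.
\item The label of $y$ is $\min_i(d_i+\dist(z_i,y))$, and the index $i$ attains this minimum whenever $y$ is incident to $f_i$.
\end{itemize}
This is a bijection for unrooted maps. With roots, it is two-to-one. In particular, there are $2|\mathcal T_n|(n+2)^k$ rooted quadrangulations with $n$ faces and $k+1$ marked vertices, not necessarily distinct.

\begin{lemma}\label{lem:count}
Let $z_0$ be a uniform vertex of $Q_n$. For $j\ge1$,
\[
|\mathcal M_{n,j}(R)|\le2|\mathcal T_n|\,R^j\,\E\big[|B_{2jR}(z_0)|^j\big].
\]
\end{lemma}

\begin{proof}
Take a map in $\mathcal M_{n,j}(R)$ and number its faces so that $d_0=0$. The edges whose two labels exceed $R$ form a forest. So the duals of the other edges connect all the faces.

If $f_i$ and $f_{i'}$ share one of these other edges, they share a vertex of label at most $R$. Then $d_i,d_{i'}<R$ and $\dist(z_i,z_{i'})\le2R$. Hence all delays lie in $[0,R)$ and all the $z_i$ lie in $B_{2jR}(z_0)$. Counting the inputs with these properties gives the bound.
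\end{proof}

A \emph{chord} of a labelled tree $\mathbf t$ is a triple $(l,c,c')$, where $1\le l\le R$ and $c,c'$ are corners with labels in $\{l,l+1\}$, such that all labels on the path between $c$ and $c'$ are at least $l$. Let $\chi_R(\mathbf t)$ be the number of chords.

\begin{lemma}\label{lem:surgery}
\begin{itemize}
\item[(i)] Let $k\ge1$ and $n\ge2k$, and let $\Phi\ge0$ be a function of the multiset of vertex labels. Then
\[
\sum_{\mathbf m\in\mathcal M_{n,k}(R)}\Phi(\mathbf m)\le2(2k)!\sum_{\mathbf t\in\mathcal T_{n-k}}\chi_R(\mathbf t)^k\,\Phi(\mathbf t).
\]
\item[(ii)] For $j\ge1$,
\[
\sum_{\mathbf t\in\mathcal T_n}\chi_R(\mathbf t)^j\le j^{2j}\,2^jj!\,|\mathcal M_{n+5j,j}(R)|.
\]
\end{itemize}
\end{lemma}

\begin{proof}
The \emph{weight} of an edge is the sum of the labels of its ends. A spanning tree is \emph{maximal} if it has the largest total weight.

(i) A spanning tree of $\mathbf m$ contains $n-k\ge n/2$ edges. So, among the maps that differ from $\mathbf m$ only by their root, at least half have their root edge in some maximal spanning tree. For each such map, choose such a tree $\mathbf t\in\mathcal T_{n-k}$. It has the same labels as the map.

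Let $e$ be one of the $k$ edges outside $\mathbf t$, and let $l$ be its smaller label. By maximality, all edges on the cycle of $\mathbf t\cup\{e\}$ have weight at least $2l$. So all labels on this cycle are at least $l$, which forces $l\le R$. Thus $e$ defines a chord of $\mathbf t$. The map is determined by $\mathbf t$, these $k$ chords, and the order of the new half-edges within each corner. There are at most $(2k)!$ such orders.

(ii) Fix $\mathbf t$. For a level $l\le R$ and a component of the subgraph induced by the labels $\ge l$, let $K$ be the set of corners of $\mathbf t$ at vertices of this component with label $l$ or $l+1$. The set of chords is the disjoint union of the sets $\{l\}\times K\times K$.

Fix $j$ such classes $(l_i,K_i)$, possibly with repetitions. We claim that at least a proportion $j^{-2j}$ of the elements of $\prod_iK_i^2$ can be drawn as $j$ non-crossing arcs. Represent the corners in contour order by the unit intervals of $[0,2n)$. Let $\nu_i$ be the uniform probability on the union of the intervals representing $K_i$.

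We use the moving-knife procedure of \cite{DS}. Sweep from left to right, and cut as soon as some unused $\nu_i$ gives mass $1/j$ to the current piece. Assign this piece to $i$ and continue. This produces disjoint intervals $J_1,\dots,J_j$ with $\nu_i(J_i)\ge1/j$. Sample two independent points from each $\nu_i$. With probability at least $j^{-2j}$, both lie in $J_i$ for every $i$, and then the arcs do not cross. This proves the claim.

Given $j$ non-crossing chords, draw each chord $(l,c,c')$ as a path of five new edges whose inner vertices have labels $l,\ l-1,\ l-1,\ l$. Add $1$ to all labels if the label $0$ has appeared. Every cycle uses one of the new paths, so the resulting map belongs to $\mathcal M_{n+5j,j}(R)$.

The middle edge of each new path is strictly the lightest edge on the cycle that this path forms with $\mathbf t$. So the middle edges belong to no maximal spanning tree, and their complement is the unique maximal spanning tree. The map therefore determines the middle edges, hence the new paths, and hence $\mathbf t$. It also determines the chords up to order and orientation, which leaves at most $2^jj!$ choices.
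\end{proof}

\subsection{Unions of balls}

For $k\ge0$, $\eps\in(0,1)$ and $r,b>0$, let $E_k(r,b)$ be the event that
\[
\eps r<D(x_i,x_j)<10r\ \ \text{for }0\le i<j\le k,\qquad
\Vol\Big\{y:\ \min_{0\le i\le k}D(x_i,y)<r\Big\}>b .
\]

\begin{proposition}\label{prop:union}
For every integer $p\ge2$, there is $C=C(k,\eps,p)$ such that, for all $r,b>0$,
\[
\P(E_k(r,b))\le Cr^{4k}\,\P(V_{(1+\eps)r}\ge b)^{1-1/p}.
\]
\end{proposition}

\begin{proof}
The case $k=0$ follows from (S2), so let $k\ge1$. Set $R_n=\lceil10ra_n\rceil$, and let $\mathbf t_n$ be uniform in $\mathcal T_{n-k}$. Lemmas \ref{lem:count} and \ref{lem:surgery}(ii), together with (S5) and (S3), give for every $j\ge1$
\begin{equation}\label{eq:chords}
\limsup_{n\to\infty}\,(na_n)^{-j}\,\E[\chi_{R_n}(\mathbf t_n)^j]\le C_j\,r^j\,\E[V_{20jr}^j]\le C_j'\,r^{5j}.
\end{equation}

Let $E^{(n)}$ be the analogue of $E_k(r,b)$ for the rescaled quadrangulation $Q_n$ with independent uniform vertices $z_0,\dots,z_k$. Take a configuration in $E^{(n)}$. Set $d_0=0$, and for $i\ge1$ choose any $d_i\in[0,\eps ra_n]$ with the parity of $\dist(z_0,z_i)$. Since quadrangulations are bipartite, \eqref{eq:delays} holds. For large $n$ there are at least $(\eps ra_n/3)^k$ choices.

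The associated labelled map belongs to $\mathcal M_{n,k}(R_n)$. Indeed, any of its cycles separates $z_0$ from some $z_i$. A geodesic from $z_0$ to $z_i$ meets this cycle at a vertex, whose label is at most $\dist(z_0,z_i)\le R_n$.

The map also has the following property, which we call $\mathcal A_n$: at least $bn-k-1$ of its vertices have a label at most $(1+\eps)ra_n$. The bijection and Lemma \ref{lem:surgery}(i) therefore give
\[
|\mathcal T_n|\,n^k(ra_n)^k\,\P(E^{(n)})\le C\,|\mathcal T_{n-k}|\,\E\big[\chi_{R_n}(\mathbf t_n)^k;\ \mathbf t_n\in\mathcal A_n\big].
\]
By H\"older's inequality and \eqref{eq:chords} with $j=kp$,
\[
\limsup_n\P(E^{(n)})\le Cr^{4k}\limsup_n\P(\mathbf t_n\in\mathcal A_n)^{1-1/p}.
\]

The labels of $\mathbf t_n$ are the distances to a uniform vertex of $Q_{n-k}$. The mass of a closed ball is upper semicontinuous, so (S5) gives
\[
\limsup_n\P(\mathbf t_n\in\mathcal A_n)\le\P(V_{(1+\eps)r}\ge b).
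\]
The event $E_k(r,b)$ is open, so $\P(E_k(r,b))\le\liminf_n\P(E^{(n)})$. The result follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:sphere}]
Fix $\beta>0$ and $\eps\in(0,1/6)$. Say that $x_0$ is \emph{good} if
\[
\Vol(B_{\eps r}(y))\ge e^{-\beta L}r^4\qquad\text{for every }y\in B_{3r}(x_0).
\]

\emph{Step 1: $\P(x_0\text{ is not good})\le Ce^{-\theta L}$.}
Divide $[0,1]$ into $\lfloor e^{\beta L}r^{-4}\rfloor$ equal intervals $J$, with left endpoints $t_J$. Their length lies between $e^{-\beta L}r^4$ and $2e^{-\beta L}r^4$. The diameter $\Delta_J$ of $\mathbf p(J)$ is at most twice the oscillation of $\hat\omega$ on $J$.

The standard bound $\E|\hat\omega(s)-\hat\omega(t)|^{4j}\le C_j|s-t|^j$ and Kolmogorov's criterion give $\E[\Delta_J^{4j}]\le C_j|J|^j$ for $j\ge2$. Hence, for $i\ge1$,
\[
\P(\Delta_J>i\eps r)\le Ci^{-4j}e^{-j\beta L}.
\]
If $x_0$ is not good, then $B_{3r}(x_0)$ meets some $\mathbf p(J)$ with $\Delta_J>\eps r$. If $i\eps r<\Delta_J\le(i+1)\eps r$, then $x_0\in B_{5ir}(\mathbf p(t_J))$. By the Cauchy--Schwarz inequality, (S2) and (S3),
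\[
\P(x_0\text{ is not good})\le\sum_J\sum_{i\ge1}\E[V_{5ir}^2]^{1/2}\,\P(\Delta_J>i\eps r)^{1/2}\le Ce^{\beta L-j\beta L/2}\sum_{i\ge1}i^{4-2j}.
\]
It suffices to take $j$ large.

\emph{Step 2: the good case.}
Suppose that $x_0$ is good and that $M(x_0,r)>Lr^4$. Take a closed set $U\ni x_0$ with $\diam U\le2r$ and $\Vol(U)>Lr^4$. By Lemma \ref{lem:cover}, $U$ is covered by at most $N$ balls of radius $r$ that meet it. Their centres lie in $B_{3r}(x_0)$.

Among these centres, select a maximal family $y_1,\dots,y_k$ such that the points $x_0,y_1,\dots,y_k$ are at mutual distances greater than $4\eps r$. Put $r'=(1+6\eps)r$.

If $x_i\in B_{\eps r}(y_i)$ for $1\le i\le k$, then the mutual distances of $x_0,\dots,x_k$ lie in $(\eps r',10r')$. Moreover, every point of $U$ is within distance $(1+5\eps)r<r'$ of one of these points. So $E_k(r',Lr^4)$ occurs. Since $x_0$ is good, this happens with conditional probability at least $(e^{-\beta L}r^4)^k$ given $(\mathbb S,x_0)$.

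By Propositions \ref{prop:union} and \ref{prop:ball}(i), for any $\theta'\in(0,\theta_4)$,
\begin{align*}
\P(x_0\text{ is good},\ M(x_0,r)>Lr^4)&\le\sum_{k=0}^N(e^{\beta L}r^{-4})^k\,\P(E_k(r',Lr^4))\\
&\le C\exp\Big(N\beta L-\frac{(1-1/p)\,\theta'L}{(1+\eps)^4(1+6\eps)^4}\Big).
\end{align*}
Choose $\theta'\in(\theta,\theta_4)$, then $p$ large and $\beta,\eps$ small. The right side is then at most $Ce^{-\theta L}$.
\end{proof}

\section{Computation of the Hausdorff measures}

\begin{proof}[Proof of Theorem \ref{thm:density}]
Let $x$ be either the root of $\partial\mathbb H$, with $\alpha=2$, or the point $x_0$ of $\mathbb S$, with $\alpha=4$. Proposition \ref{prop:bdry} with scaling in the first case, and Proposition \ref{prop:sphere} in the second, give
\[
\P(M(x,r)>Lr^\alpha)\le Ce^{-\theta L}\qquad\text{for all }r\le1\le L,
\]
for every $\theta\in(0,\theta_\alpha)$.

Fix $s\in(0,1)$ and $\eta>0$, and take $r=s^n$ and $L=(1+\eta)\theta^{-1}\log n$. The resulting probabilities are summable. Since $M(x,r)$ is monotone in $r$, the Borel--Cantelli lemma gives
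\[
\limsup_{r\downarrow0}\frac{M(x,r)}{h_\alpha(r)}\le\frac{1+\eta}{s^\alpha\theta}\qquad\text{a.s.}
\]
Letting $s\uparrow1$, $\eta\downarrow0$ and $\theta\uparrow\theta_\alpha$, we see that this upper limit is at most $1/\theta_\alpha$.

On the other hand, $\limsup_{r\downarrow0}\mu(B_r(x))/h_\alpha(r)\ge1/\theta_\alpha$ a.s. In $\partial\mathbb H$ this follows from (D4), because $\lambda(B_r(0))\ge O_r$. In $\mathbb S$ it follows from Proposition \ref{prop:ball}(ii) and (S2). As $\mu(B_r(x))\le M(x,r)$, we obtain \eqref{eq:density} at $x$.

For the sphere, this is the statement of the theorem. For the disk, (D3) transfers \eqref{eq:density} to the root of $\partial\mathbb D$. Then (D2) and Fubini's theorem extend it to $\lambda$-almost every point.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:disk} and \ref{thm:sphere} and of Corollary \ref{cor:half}]
By (D1), (S1) and Theorem \ref{thm:density}, Lemma \ref{lem:density} applies almost surely to $\partial\mathbb D$ and to $\mathbb S$. The constants are
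\[
4\theta_2=6\pi^2\qquad\text{and}\qquad16\,\theta_4=\frac{3\,\Gamma(1/4)^8}{32\pi^2}.
\]
By (D1), the first one is also the constant of $\partial\mathbb H$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Bet} J.~Bettinelli, Scaling limit of random planar quadrangulations with a boundary, \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 51 (2015).
\bibitem{BM} J.~Bettinelli, G.~Miermont, Compact Brownian surfaces I. Brownian disks, \emph{Probab. Theory Related Fields} 167 (2017).
\bibitem{Bou} N.~Bousquet, W.~Cames van Batenburg, L.~Esperet, G.~Joret, W.~Lochet, C.~Muller, F.~Pirot, Packing and covering balls in graphs excluding a minor, \emph{Combinatorica} 41 (2021).
\bibitem{CC} A.~Caraceni, N.~Curien, Geometry of the uniform infinite half-planar quadrangulation, \emph{Random Structures Algorithms} 52 (2018).
\bibitem{CEV} V.~Chepoi, B.~Estellon, Y.~Vax\`es, Covering planar graphs with a fixed number of balls, \emph{Discrete Comput. Geom.} 37 (2007).
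\bibitem{CT} Z.~Ciesielski, S.~J.~Taylor, First passage times and sojourn times for Brownian motion in space and the exact Hausdorff measure of the sample path, \emph{Trans. Amer. Math. Soc.} 103 (1962).
\bibitem{CLG} N.~Curien, J.-F.~Le Gall, The hull process of the Brownian plane, \emph{Probab. Theory Related Fields} 166 (2016).
\bibitem{DS} L.~E.~Dubins, E.~H.~Spanier, How to cut a cake fairly, \emph{Amer. Math. Monthly} 68 (1961).
\bibitem{Duh} X.~Duhalde, Uniform Hausdorff measure of the level sets of the Brownian tree, \emph{ALEA} 11 (2014).
\bibitem{Fed} H.~Federer, \emph{Geometric Measure Theory}, Springer, 1969.
\bibitem{LGdisks} J.-F.~Le Gall, Brownian disks and the Brownian snake, \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 55 (2019).
\bibitem{LGbdry} J.-F.~Le Gall, The Brownian disk viewed from a boundary point, \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 58 (2022).
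\bibitem{LGvol} J.-F.~Le Gall, The volume measure of the Brownian sphere is a Hausdorff measure, \emph{Electron. J. Probab.} 27 (2022), no.~113.
\bibitem{LGW} J.-F.~Le Gall, M.~Weill, Conditioned Brownian trees, \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 42 (2006).
\bibitem{MD} A.~Metz-Donnadieu, The Hausdorff measure of the boundary of the Brownian disk, arXiv:2411.16541.
\bibitem{Mie} G.~Miermont, Tessellations of random maps of arbitrary genus, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 42 (2009).
\end{thebibliography}

\end{document}
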